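\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The eighth Busemann--Petty problem]{Curvature images and the eighth Busemann--Petty problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer the eighth problem of Busemann and Petty (Math. Scand. 4 (1956) 88--94) in every dimension $n\geq 3$: an origin-symmetric convex body whose curvature function is proportional to the $(n+1)$-st power of its central section function is an ellipsoid. We view such a body as a fixed point of a curvature image operator and compare two estimates for its affine isoperimetric ratio.
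\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be an origin-symmetric convex body in $\mathbb{R}^n$ with curvature function $f_K$. We are concerned with the equation
\begin{align}\label{bp}
f_K(u)=C\,|K\cap u^{\perp}|^{n+1}\quad\forall u\in\Sp,
\end{align}
where $C>0$ is a constant and $|\cdot|$ is volume in the appropriate dimension. The class of solutions is invariant under $GL(n)$, so it contains all origin-centered ellipsoids. We show that it contains nothing else.

The question goes back to 1956, when Busemann and Petty \cite{BP} listed ten problems on symmetric convex bodies. The first of them, on comparing volumes by means of central sections, was settled in the 1990s; see \cite{Gardner} for its history. The eighth asks whether \eqref{bp} characterizes ellipsoids for $n\geq3$. In the plane this had been shown by Petty \cite{Petty55}. In higher dimensions, Alfonseca, Nazarov, Ryabogin and Yaskin \cite{ANRY} gave a positive answer for bodies sufficiently close to the ball in the Banach--Mazur distance. Their proof linearizes \eqref{bp} and uses spherical harmonics.

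Our starting point is the monotonicity that Ivaki \cite{Ivaki}, building on Lutwak \cite{Lutwak}, used to iterate curvature images. Write $V$ for volume, normalized to be one on the unit ball, and $M^{\ast}$ for the polar of an origin-symmetric convex body $M$. Petty's curvature image $\Lambda M$ is the origin-symmetric solution of the Minkowski problem
\[f_{\Lambda M}=\frac{V(M)}{V(M^{\ast})}\,h_M^{-n-1}.\]
Let $\sigma$ be the uniform probability measure on $\Sp$, and let
\[\mathcal{B}(K)=V(K)^{1-n}\left(\int_{\Sp} f_K^{\frac{n}{n+1}}d\sigma\right)^{n+1}\]
be the affine isoperimetric ratio. The inequalities of Minkowski, H\"older and Blaschke--Santal\'o give, in this order,
\begin{align}\label{chain}
V(M)V(M^{\ast})\leq \mathcal{B}(\Lambda M)\leq V(\Lambda M)V((\Lambda M)^{\ast})\leq 1.
\end{align}
In \cite{Ivaki}, chains of this kind drive the iterations to fixed points.

Equation \eqref{bp} says that, up to dilation, $K$ is a fixed point of
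\[K\mapsto \Lambda((IK)^{\ast}),\]
where $IK$ is the intersection body. In the plane $IK$ is a rotated copy of $K$, so the first two inequalities in \eqref{chain} become equalities. For $n\geq3$ we do not know how $I$ affects the volume product. We therefore follow the middle term of \eqref{chain} and put $t=\mathcal{B}(K)^{-1/n}$. Let $s\geq1$ be the isotropic constant of $K$ divided by that of the ball. For a solution of \eqref{bp} we establish three facts.
\begin{enumerate}
  \item A suitably normalized volume radius $N$ of $IK$ satisfies $1\leq N\leq s$.
  \item There is an explicit $c_n>2$ such that $t\geq s^{c_n}$.
  \item The number $t$ is bounded above in terms of $N$ and $s$. In view of (1), the bound implies $t\leq s^{c_n'}$ for some $c_n'<c_n$.
\end{enumerate}
Together they force $s=1$, which gives our result.

\begin{theorem}\label{main}
Let $n\geq3$. If an origin-symmetric convex body $K\subset\mathbb{R}^n$ satisfies \eqref{bp}, then $K$ is an ellipsoid.
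\end{theorem}

\begin{remark}
No smoothness is assumed. As in \cite{ANRY}, equation \eqref{bp} means that its right-hand side is the density of the surface area measure of $K$.
\end{remark}

Fact (2), and fact (3) for $n\geq10$, rest on a weighted identity for the Brenier map from the Gaussian measure. The unweighted identity is due to Kolesnikov \cite{Kol}; see also Klartag--Kolesnikov \cite{KK}. The idea of combining a twice differentiated Monge--Amp\`ere equation with the symmetry of the third derivatives and a Poincar\'e inequality appears, for moment maps, in Chen--Klartag \cite{CK} and Letwin \cite{Letwin}. Gaussian transport was recently used by Kipp--Milman \cite{KM} to bound isotropic constants; the sharp bound is in \cite{OAI}. Here we need estimates that are exact for ellipsoids and have explicit constants, and we prove them in full. The entropy in Lemma \ref{entropy} was studied by Paouris--Werner \cite{PW}, and its nonnegativity is a case of the reverse log-Sobolev inequality of \cite{AKSW}.

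\section{Background and notation}
Our general references are \cite{Gardner,Schneider}. All convex bodies below are origin-symmetric. We write $h_K$, $\rho_K$ and $\|\cdot\|_K$ for the support function, radial function and norm of $K$. Integrals with respect to $\sigma$ are over $\Sp$, and $\|\cdot\|_p$ is the norm of $L^p(\sigma)$. The unit ball has volume $\omega_n$, so that
\[V(K)=\frac{|K|}{\omega_n}=\int\rho_K^n\,d\sigma,\qquad V(K^{\ast})=\int h_K^{-n}d\sigma.\]
The Blaschke--Santal\'o inequality reads $V(K)V(K^{\ast})\leq1$. If $K$ has a curvature function, Minkowski's inequality reads
\[\left(\int h_Mf_K\,d\sigma\right)^n\geq V(K)^{n-1}V(M).\]

The intersection body and the projection body are normalized by
\[\rho_{IK}(u)=\frac{|K\cap u^{\perp}|}{\omega_{n-1}},\qquad
h_{\Pi K}(v)=\frac{|P_{v^{\perp}}K|}{\omega_{n-1}}=\frac{\int|\langle u,v\rangle|f_K(u)\,d\sigma}{\int|u_1|\,d\sigma},\]
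where $P_{v^\perp}$ is the orthogonal projection. Busemann proved that $IK$ is convex and that $V(IK)\leq V(K)^{n-1}$. Polar coordinates give $\|\rho_{IK}\|_1=\int\rho_K^{n-1}d\sigma$. The projection of $K\cap u^\perp$ onto $v^\perp$ has volume $|\langle u,v\rangle|\,|K\cap u^\perp|$ and lies in $P_{v^\perp}K$. Hence
\begin{align}\label{inclusion}
IK\subset\Pi K.
\end{align}
We also use the sharp form of Hensley's inequalities \cite{Hensley,Fradelizi},
\begin{align}\label{hensley}
\frac1{12}\leq\frac{|K\cap u^{\perp}|^2}{|K|^3}\int_K\langle x,u\rangle^2dx\leq\frac{n^2}{2(n+1)(n+2)},
\end{align}
and Wallis' bounds $2\pi/(n+1)\leq(\omega_n/\omega_{n-1})^2\leq2\pi/n$.

Let $G$ be a standard Gaussian vector in $\mathbb{R}^n$. Put $\psi_K=\frac12\|\cdot\|_K^2$, and let $X_K$ have the density $(2\pi)^{-n/2}V(K)^{-1}e^{-\psi_K}$. Then $\|X_K\|_K$ has the law of $|G|$ and is independent of the boundary point $\xi_K=X_K/\|X_K\|_K$. The direction of $\xi_K$ has the law $\rho_K^nd\sigma/V(K)$, and the outer unit normal at $\xi_K$ has the law $h_Kf_Kd\sigma/V(K)$. We set
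\[\Sigma_K=\E\, X_K\otimes X_K=n\,\E\,\xi_K\otimes\xi_K.\]
If $K$ is of class $C^2_+$ and $u$ is the normal at $x\in\partial K$, then
\begin{align}\label{det}
\det D^2\psi_K(x)=\frac{1}{h_K^{n+1}(u)f_K(u)}.
\end{align}

The centroid body is given by
\[h_{\Gamma K}(v)=\sqrt{\pi/2}\;\E|\langle X_K,v\rangle|=\frac{\int|\langle u,v\rangle|\rho_K^{n+1}(u)\,d\sigma}{V(K)\int|u_1|\,d\sigma}.\]
The operator $\Gamma$ commutes with $GL(n)$, and
\begin{align}\label{mean}
\int h_{\Gamma K}\,d\sigma=\frac{1}{V(K)}\int\rho_K^{n+1}d\sigma=\E|\xi_K|.
\end{align}
Every symmetric log-concave random variable $Z$, in particular every marginal of $X_K$, satisfies $\E Z^2\leq2(\E|Z|)^2$; see \cite{KPB}.

Finally, we record the monotone form of l'H\^opital's rule.
\begin{lemma}\label{hopital}
Let $P,Q\in C^1(0,\infty)$ vanish at $1$, and let $(z-1)Q'(z)>0$ for $z\neq1$. If $P'/Q'$ extends to a continuous increasing (decreasing) function on $(0,\infty)$, then so does $P/Q$.
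\end{lemma}
\begin{proof}
The quotient $P(z)/Q(z)$ is the average of $P'/Q'$ between $1$ and $z$ with the weight $|Q'|$.
\end{proof}

\section{Transport from the Gaussian measure}
In this section $K$ is of class $C^2_+$. Then $\psi=\psi_K$ is $C^{1,1}$, and $\varepsilon\,\Id\leq D^2\psi\leq\varepsilon^{-1}\Id$ away from the origin for some $\varepsilon>0$. Let $T=\nabla\phi$ be the Brenier map from the law of $G$ to that of $X_K$. It is odd, by uniqueness. Put
\[J=D^2\phi,\qquad U=J^{-1},\qquad H=(D^2\psi)\circ T.\]
Caffarelli's contraction theorem \cite{Caf00}, applied to $T$ and $T^{-1}$, shows that $J$ and $U$ are bounded. The potential $\phi$ is locally $C^{2,\alpha}$ (see \cite{CF}) and solves
\begin{align}\label{MA}
\psi(T(x))+\log V(K)=\tfrac12|x|^2+\log\det J(x).
\end{align}
Linear elliptic theory then gives $\phi\in C^3\cap W^{4,2}_{\mathrm{loc}}$. Inside expectations, these functions are evaluated at $G$.

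\begin{definition}
We say that $K$ is \emph{balanced} if $\E J=\Id$.
\end{definition}

\begin{lemma}\label{position}
Some image of $K$ under $GL(n)$ is balanced.
\end{lemma}
\begin{proof}
For a matrix $\ell$, let $\mathcal{T}(\ell)$ be the maximum of $\E\langle \ell X_K,G\rangle$ over all couplings. This is the support function of the compact convex set of matrices $\E\,G\otimes X_K$, and it is positive for $\ell\neq0$. Thus it attains a minimum on $SL(n)$. Replacing $K$ by a linear image, we may assume that the minimum is at $\Id$. The optimal coupling there is unique, so $\mathcal{T}$ is differentiable at $\Id$ with gradient $\E\,G\otimes T=\E J$. By Lagrange's rule, $\E J$ is a multiple of $\Id$. It remains to dilate $K$.
\end{proof}

For a function $\varphi$ of $\lambda>0$, write $\M[\varphi]=\E\tr\varphi(J)$. We use the abbreviations
\[\tau=\lambda-1,\qquad q=q(\lambda)=\lambda-1-\log\lambda.\]
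Suppose $K$ is balanced, so that $\M[\tau]=0$. Then
\begin{align}\label{basic}
\log V(K)=\M[\log\lambda]=-\M[q],\qquad \tr\Sigma_K-n\leq\tfrac13\M[\tau^2].
\end{align}
The first relation is the expectation of \eqref{MA}. For the second, note that $T-G$ is odd and orthogonal to linear functions. Its Hermite expansion therefore starts in degree three, and
\[\tr\Sigma_K-n=\E|T-G|^2\leq\tfrac13\E|J-\Id|^2.\]
Here and below, matrices and tensors carry the Hilbert--Schmidt norm.

\begin{lemma}\label{weighted}
Suppose $K$ is balanced. Let $g\in C^1(0,\infty)$ be convex and nondecreasing. Put $w=g/\lambda$, and let $F'=\sqrt{g'}/\lambda$. Then for every $c\in\mathbb{R}$,
\[\E\tr\big(w(J)JHJ\big)\leq\M\big[w-4c\,\tau F+2c^2\tau^2\big].\]
\end{lemma}
\begin{proof}
Let $\mathcal{L}v=\tr(UD^2v)-\langle\nabla\psi(T),\nabla v\rangle$. Differentiating \eqref{MA} once gives $\nabla\psi(T)=U(x+\nabla\log\det J)$. Since $\operatorname{div}U=-U\nabla\log\det J$, it follows that
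\[\E[\chi\,\mathcal{L}v]=-\E\langle U\nabla \chi,\nabla v\rangle\]
for compactly supported $\chi\in C^1$. Differentiating \eqref{MA} twice gives, almost everywhere,
\begin{align}\label{second}
JHJ=\Id+\mathcal{L}J-\mathcal{Q},\qquad \mathcal{Q}_{ij}=\tr(U\,\partial_iJ\,U\,\partial_jJ).
\end{align}
Testing the trace of \eqref{second} with $\chi^2$, where $0\leq\chi\leq1$, we find
\[\E[\chi^2\tr\mathcal{Q}]\leq n+C\,\E[\chi|\nabla\chi||\nabla J|].\]
As $\tr\mathcal{Q}$ is comparable to $|\nabla J|^2$, this shows that $\E|\nabla J|^2<\infty$. We may therefore test \eqref{second} with $\chi w(J)$ and let $\chi\to1$. The result is
\[\E\tr\big(w(J)JHJ\big)=\M[w]-\E\,\mathcal{E},\]
where
\[\mathcal{E}=\sum_{a,b}U_{ab}\tr\big(\partial_a(w(J))\,\partial_bJ\big)+\tr\big(w(J)\mathcal{Q}\big).\]

We claim that $\mathcal{E}\geq|\nabla (F(J))|^2$. At a given point, choose coordinates in which $J$ is diagonal with entries $\lambda_i$. For a $C^1$ function $\varphi$, let $\varphi[i,j]$ be its divided difference at $\lambda_i,\lambda_j$, so that $\partial_k(\varphi(J))_{ij}=\varphi[i,j]\phi_{ijk}$. The numbers $p_{ijk}=\phi_{ijk}^2/(\lambda_i\lambda_j\lambda_k)$ are nonnegative and symmetric in their indices. Using this symmetry and the identity
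\[\lambda_i\lambda_j\,w[i,j]+\frac{g(\lambda_i)+g(\lambda_j)}2=\frac{\lambda_i+\lambda_j}{2}\,g[i,j],\]
we obtain
\[\mathcal{E}=\sum p_{ijk}\big(\lambda_i\lambda_j\,w[i,j]+g(\lambda_k)\big)=\sum p_{ijk}\,g[i,j]\,\lambda_i.\]
The Cauchy--Schwarz inequality on the interval between $\lambda_i$ and $\lambda_j$ gives $F[i,j]^2\leq g[i,j]/(\lambda_i\lambda_j)$. Hence
\begin{align*}
\mathcal{E}-|\nabla (F(J))|^2&\geq\sum p_{ijk}\,g[i,j](\lambda_i-\lambda_k)\\
&=\frac12\sum p_{ijk}\big(g[i,j]-g[k,j]\big)(\lambda_i-\lambda_k),
\end{align*}
which is nonnegative because $g$ is convex. This proves the claim.

The entries of $F(J)$ are even, and the Gaussian spectral gap on even functions is $2$. Since $\E(J-\Id)=0$, we conclude that
\[\E\,\mathcal{E}\geq2\,\E|F(J)-\E F(J)|^2\geq4c\,\M[\tau F]-2c^2\M[\tau^2].\qedhere\]
\end{proof}

\section{Two dimension-free estimates}
We apply Lemma \ref{weighted} with two different weights. The first estimate will be used for a solution of \eqref{bp}, and the second for its intersection body.

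\begin{lemma}\label{entropy}
If $K$ is of class $C^2_+$ and $V(K)=1$, then
\[\int\log\big(h_K^{n+1}f_K\big)\,h_Kf_K\,d\sigma\geq\frac94\log\det\Sigma_K.\]
\end{lemma}
\begin{proof}
The quantities
\[\Delta=-\E\log\det H-2\log V(K),\qquad D=\tfrac12\log\det\Sigma_K-\log V(K)\]
are $GL(n)$-invariant. By \eqref{det}, we have to show that $\Delta\geq\frac92D$. To do so, we drop the volume normalization and assume that $K$ is balanced. Then \eqref{basic} gives
\[D\leq\M\big[q+\tfrac16\tau^2\big],\qquad\Delta=-\E\log\det(JHJ).\]
In Lemma \ref{weighted}, take
\[w=\frac{1+\lambda^2}2,\qquad \sqrt2F=\Phi:=\int_1^\lambda\frac{\sqrt{1+3z^2}}{z}\,dz,\qquad c=\frac{9\sqrt2}8.\]
Since $\log\det(w(J)JHJ)\leq\tr(w(J)JHJ)-n$, we get
\[\Delta\geq\M\big[\tfrac92\tau\Phi-\tfrac{81}{16}\tau^2-q(w)\big].\]
Thus it suffices to prove, for all $\lambda>0$, that
\begin{align}\label{scalar1}
\tfrac92\big(\tau\Phi-q(\lambda)\big)\geq\tfrac{93}{16}\tau^2+q(w).
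\end{align}
Note that
\[q(w)=\frac{\tau^2}2+\int_0^\tau\frac{z^2\,dz}{2+2z+z^2}.\]

Let $\tau\geq0$. As $2+2z+z^2\geq4z$, we have $q(w)\leq\frac58\tau^2$. Moreover, $\sqrt{1+3z^2}\geq(1+3z)/2$ and $\log\lambda\geq2\tau/(2+\tau)$. Hence
\[\tau\Phi\geq\tfrac12\tau\log\lambda+\tfrac32\tau^2\geq q(\lambda)+\tfrac32\tau^2,\]
and \eqref{scalar1} follows from $\frac{27}4>\frac{103}{16}$.

Let $\tau=-y$ with $0<y<1$. Now $q(w)\leq y^2/2$, so it is enough to show that $\tau\Phi-q(\lambda)\geq\frac{101}{72}y^2$. For $0\leq z\leq 1$,
\[1+3z^2-\big(1+\tfrac32z^2-\tfrac12z^3\big)^2=\tfrac14z^3(1-z)^2(4-z)\geq0.\]
Therefore $-\Phi\geq-\log\lambda+y-\frac14y^2-\frac16y^3$. Since
\[-y\log\lambda-q(\lambda)=\sum_{j\geq2}\frac{y^j}{j(j-1)},\]
we arrive at
\begin{align*}
\frac{\tau\Phi-q(\lambda)}{y^2}&\geq\frac32-\Big(\frac y{12}-\frac{y^4}{30}\Big)-\Big(\frac{y^2}{12}-\frac{y^3}{20}\Big)\\
&\geq\frac32-\frac1{16}-\frac1{30}>\frac{101}{72}.\qedhere
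\end{align*}
\end{proof}

\begin{lemma}\label{centroid}
Let $L$ be a convex body and $\kappa>0$. If $\kappa L\subset\Gamma L$, then
\[\kappa\leq\big(\|\rho_L\|_n\,\|1/\rho_L\|_2\big)^{7/5}.\]
\end{lemma}
\begin{proof}
The right-hand side and the largest admissible $\kappa$ are continuous in $L$, so we may assume that $L$ is of class $C^2_+$. Put
\[a=n\log\big(\|\rho_L\|_n\|1/\rho_L\|_2\big).\]
Choose $\ell\in GL(n)$ such that $M=\ell L$ is balanced, and let $\psi,T,J,U,H$ refer to $M$.

\emph{Step 1: a lower bound for $a$.} Let $S=(\ell\ell^{t})^{1/2}$. Then $\|SG\|_M$ has the law of $\|G\|_L$. Integrating by parts with respect to $e^{-\psi}$, and using $\langle\nabla\psi(y),z\rangle\leq\|y\|_M\|z\|_M$, we find
\[\tr(S\,\E U)=\E\langle\nabla\psi(T),SG\rangle\leq\E\big[\|T\|_M\|SG\|_M\big]\leq n\|1/\rho_L\|_2.\]
We have $V(M)=V(L)\det S$. Thus the arithmetic--geometric mean inequality and \eqref{basic} yield
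\[a\geq\log\det\E U+\M[\log\lambda].\]
Let $\zeta(z)=z-1$ for $z\leq1$ and $\zeta(z)=\log z$ for $z\geq1$. This function is concave, and hence so is $\tr\zeta(\cdot)$ on symmetric matrices. Because $\E U\geq\E(2\,\Id-J)=\Id$, Jensen's inequality gives
\[\log\det\E U=\tr\zeta\Big(\E\big[U+\tfrac12(J-\Id)\big]\Big)\geq\M\big[\zeta(\lambda^{-1}+\tfrac12\tau)\big].\]
Consequently,
\begin{align}\label{alpha}
a\geq\M[\alpha],\qquad\alpha:=\zeta(\lambda^{-1}+\tfrac12\tau)+\log\lambda-\tfrac12\tau.
\end{align}

\emph{Step 2: we show that $\M[\tau^2]\leq5a$.} In Lemma \ref{weighted}, take $g=\frac43\tau_+^3$, $F=2q\,\mathbf{1}_{\{\tau>0\}}$ and $c=\frac58$. The left-hand side there is nonnegative. Adding $\M[\tau^2]$ to both sides, we get
\[\M[\tau^2]\leq\M[\beta],\qquad\beta:=\frac{57}{32}\tau^2+\frac{4\tau_+^3}{3\lambda}-5\tau_+q.\]
In view of \eqref{alpha}, it suffices to check that $\beta\leq5\alpha$. Observe that
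\[\lambda^{-1}+\tfrac12\tau=1+\frac{\tau(\tau-1)}{2\lambda}.\]

Let $\tau=-y<0$, and put $z=y(1-y)/2$. Then
\[\alpha=\log(1-z)+\frac y2\geq\frac y2-z-\frac{z^2}{2(1-z)}\geq\frac38y^2,\]
which is enough because $\frac{15}8>\frac{57}{32}$.

For $\tau>0$, put
\[k=\frac{\lambda q}{\tau^2}=\int_0^1\frac{z\,dz}{z+(1-z)/\lambda},\qquad\theta=\frac{\tau-1}{\lambda}=1-\frac2\lambda.\]
The integral shows that $k$ is an increasing convex function of $\theta$. At $\theta=0$ its value is $2-2\log2\in(0.613,0.614)$ and its slope is $6\log2-4>0.158$. Since $\zeta(z)\geq z-1-\frac12(z-1)_+^2$, we have $\alpha\geq\tau^2/\lambda-q-\frac18\tau^2\theta_+^2$. It follows that
\[\frac{\lambda}{\tau^2}(\beta-5\alpha)\leq(\tau-1)\Big(\frac{299}{96}-5k+\frac58\theta_+\Big)-\frac5{48}.\]
If $\tau\leq1$, then $k<0.614$, the large parenthesis is positive, and the right-hand side is negative. If $\tau\geq1$, the parenthesis is at most $0.05-0.165\,\theta$. For $1\leq\tau\leq3$ the product is thus at most $0.1<\frac5{48}$. For $\tau\geq3$ we have $\theta\geq\frac12$, and the product is negative. This completes Step 2.

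\emph{Step 3: the centroid body.} Put $\tilde M=\Sigma_M^{-1/2}M$ and $Y=\Sigma_M^{-1/2}T(G)$. Then $Y$ has the law of $X_{\tilde M}$, and its covariance is $\Id$. By Jensen's inequality, \eqref{basic} and Step 2,
\begin{align}\label{eta}
\eta:=\frac1n\E\langle Y,G\rangle=\frac1n\tr\Sigma_M^{-1/2}\geq\Big(\frac1n\tr\Sigma_M\Big)^{-1/2}\geq e^{-\frac{5a}{6n}}.
\end{align}
Let $h=h_{\Gamma\tilde M}$. From $\kappa\tilde M\subset\Gamma\tilde M$ we get $\kappa\langle Y,G\rangle\leq\|Y\|_{\tilde M}\,h(G)$. The Cauchy--Schwarz inequality then gives
\begin{align}\label{kappa eta}
\kappa\eta\leq\|h\|_2.
\end{align}

Fix $v\in\Sp$. The random variables $|\langle Y,v\rangle|$ and $|\langle G,v\rangle|$ are unit vectors in $L^2$. Let $\gamma$ and $\gamma_0$ be their angles with the constant function $1$. Then $\cos\gamma_0=\sqrt{2/\pi}$, and $\gamma\leq\pi/4$ by log-concavity. By the triangle inequality for angles, the distance between the two vectors is at least $2\sin(|\gamma-\gamma_0|/2)$. Since $\frac\pi2\sin^2(\frac\pi8+\frac{\gamma_0}2)=0.677\ldots$, we obtain
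\[(h(v)-1)^2=\frac\pi2\Big(2\sin\frac{\gamma+\gamma_0}2\sin\frac{\gamma-\gamma_0}2\Big)^2\leq0.68\,\E\langle Y-G,v\rangle^2.\]
The $\sigma$-average of $\E\langle Y-G,v\rangle^2$ is $2(1-\eta)$, and $\|h\|_1\leq1$ by \eqref{mean}. Hence
\[\|h\|_2^2\leq1+\|h-1\|_2^2\leq1+1.36(1-\eta)\leq\eta^{-1.36}.\]
Now \eqref{kappa eta} and \eqref{eta} give $\kappa\leq\eta^{-1.68}\leq e^{\frac{7a}{5n}}$.
\end{proof}

\section{Identifying the fixed points}
We now prove Theorem \ref{main}. Let $K$ solve \eqref{bp}. Since $IK$ is convex, $f_K$ is positive and Lipschitz. By Caffarelli's regularity theorem for the Minkowski problem \cite{Caf90a,Caf90b}, $K$ is of class $C^2_+$. Linear images of solutions are solutions (see \cite[Section 2]{ANRY}), so we may assume that
\[V(K)=1,\qquad\Sigma_K=s^2\,\Id\quad\text{for some }s>0.\]
With $\xi=\xi_K$, we have
\begin{align}\label{moments}
\E|\xi|^2=\int\rho_K^{n+2}d\sigma=s^2,\qquad\E|\xi|^{-n}=1.
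\end{align}
By H\"older's inequality $s\geq1$, with equality only if $K$ is a ball. Our aim is to show that $s=1$.

Define $L$ by $\rho_L^{n+1}=f_K$. It is a dilate of $IK$, hence convex, and $K$ is a dilate of $\Lambda (L^{\ast})$. Since $\int h_{L^{\ast}}f_K\,d\sigma=V(L)$, the chain \eqref{chain} for $M=L^\ast$ takes the form
\begin{align}\label{chain2}
V(L)V(L^{\ast})\leq V(L)^{n+1}\leq V(K^{\ast})\leq1.
\end{align}
Put
\[t=\mathcal{B}(K)^{-\frac1n}=V(L)^{-\frac{n+1}n},\qquad r=s\rho_{IK},\qquad N=\|r\|_n.\]
We have $\|r\|_1=s\,\E|\xi|^{-1}\geq1$ by Jensen's inequality. Together with Busemann's inequality, \eqref{hensley} and Wallis' bounds, this gives
\begin{align}\label{r}
1\leq\|r\|_1\leq N\leq s,\qquad\frac\pi6\leq r^2\leq\frac{\pi n}{n+1}.
\end{align}
Moreover, $\rho_L=V(L)^{1/n}r/N$ and $\Pi K=V(L)\Gamma L$. Thus \eqref{inclusion} becomes
\begin{align}\label{kappa}
\kappa L\subset\Gamma L,\qquad\kappa=\frac{Nt}{s}.
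\end{align}

\begin{lemma}\label{lower}
We have $t\geq s^{c_n}$, where
\[c_n=\frac{4.23}{A_n},\qquad A_n=\max\Big\{\frac32,\frac{7n-3}{5n-5}\Big\}.\]
In particular, $c_n=2.82$ for $n\geq9$.
\end{lemma}
\begin{proof}
Write $m=n+1$ and $A=A_n$. Let $W$ be the value of $h_K\rho_L$ at the normal to $K$ at $\xi$. By \eqref{chain2} and Lemma \ref{entropy},
\begin{align}\label{W}
\E W^{-1}=V(L),\quad\E W^{-m}=V(K^{\ast})\leq1,\quad m\,\E\log W\geq\tfrac92n\log s.
\end{align}
Since $V(L)\leq1\leq N$, we have $\rho_L\leq r$, and \eqref{r} implies
\begin{align}\label{W bound}
W^2\leq\frac{\pi n}m|\xi|^2.
\end{align}
In particular, $\E\log W\leq\frac12\log\pi+\log s$. With \eqref{W}, this gives $\log s\leq\frac4{19}\log\pi<\frac14$. Therefore
\begin{align}\label{apriori}
s^2-1\leq2.6\log s.
\end{align}

Consider the functions
\[P(z)=\log z+\frac{z^{-m}-1}m,\qquad Q(z)=1-\frac1z+\frac{z^{-m}-1}m.\]
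We claim that
\begin{align}\label{PQ}
P(z)-AQ(z)\leq\tfrac8{243}(z^2-4)_+\quad\forall z>0.
\end{align}
The left-hand side is at most $\log z-A(1-z^{-1})+(A-1)/m$. This majorant is negative at $z=2$, by the choice of $A$ and because $\log2<0.7$. Its derivative is at most $(z-\frac32)/z^2\leq\frac{16}{243}z$. This proves \eqref{PQ} for $z\geq2$. The quotient $P'/Q'=(z^m-1)/(z^{m-1}-1)$ is increasing, so Lemma \ref{hopital} extends the inequality $P\leq AQ$ from $z=2$ to all $z\leq2$.

For $n\geq3$ we have $\frac{4m}{\pi n}\geq1+\frac2n$. The function $z^2-1+\frac2n(z^{-n}-1)$ is nonnegative and exceeds $z^2-1-\frac2n$. Hence, by \eqref{W bound},
\[(W^2-4)_+\leq\frac{\pi n}m\Big(|\xi|^2-1+\frac2n\big(|\xi|^{-n}-1\big)\Big).\]
Now put $z=W$ in \eqref{PQ} and take expectations. Using \eqref{moments}, \eqref{W} and $m(1-V(L))\leq n\log t$, we find
\[\frac92\log s-A\log t\leq\frac{8\pi}{243}(s^2-1).\]
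By \eqref{apriori}, the right-hand side is at most $0.27\log s$.
\end{proof}

It remains to bound $t$ from above. We distinguish two ranges of the dimension.

\subsection*{The case $3\leq n\leq9$} By Jensen's inequality and the first inequality of \eqref{chain2},
\[\int h_L\,d\sigma\geq V(L^{\ast})^{-1/n}\geq V(L)^{-1}.\]
On the other hand, \eqref{mean} gives $\int h_{\Gamma L}\,d\sigma=V(L)^{1/n}N^{-n-1}\int r^{n+1}d\sigma$. Thus \eqref{kappa} implies
\begin{align}\label{low}
\int r^{n+1}d\sigma\geq\kappa tN^{n+1}=\frac{t^2N^{n+2}}s.
\end{align}
Apply Lemma \ref{hopital} to
\[P(z)=nz^{n+1}-(n+1)z^n+1,\qquad Q(z)=z^n-nz+n-1.\]
The quotient $P'/Q'=(n+1)z^{n-1}/(1+z+\dots+z^{n-2})$ is increasing, and $r\leq1.69$ by \eqref{r}. Hence $P(r)\leq b_nQ(r)$ for any $b_n\geq P(1.69)/Q(1.69)$. The table lists admissible values of $b_n$, together with $2c_n$ rounded down.
\[\begin{array}{c|ccccccc}
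n&3&4&5&6&7&8&9\\\hline
b_n&3.51&3.50&3.73&4.09&4.53&5.03&5.58\\
2c_n&4.70&5.07&5.28&5.42&5.51&5.58&5.64
\end{array}\]
Since $\|r\|_1\geq1$, we have $\int Q(r)\,d\sigma\leq N^n-1$. By Bernoulli's inequality,
\[\int r^{n+1}d\sigma\leq1+\frac{n+1+b_n}n(N^n-1)\leq N^{n+1+b_n}.\]
Combining this with \eqref{low}, Lemma \ref{lower} and $N\leq s$, we arrive at
\[s^{2c_n}\leq t^2\leq sN^{b_n-1}\leq s^{b_n}.\]
As $b_n<2c_n$, it follows that $s=1$.

\subsection*{The case $n\geq10$} Let $R=\|r\|_{10}$, so that $1\leq R\leq N$. We first show that
\begin{align}\label{negative moment}
\|1/r\|_2\leq R.
\end{align}
This time take
\[P(z)=z^{-2}-1+\tfrac15(z^{10}-1),\qquad Q(z)=1-z+\tfrac1{10}(z^{10}-1).\]
Then
\[\frac{P'}{Q'}=2+\frac2{z^3+z^6+z^9},\qquad\frac{(z^2P)'}{Q'}=\frac{12}5\,z\,\frac{z^{10}-1}{z^9-1}.\]
By Lemma \ref{hopital}, $P/Q$ decreases and $z^2P/Q$ increases. At $z_0=\sqrt{\pi/6}$ we have $P(z_0)<0.718$ and $Q(z_0)>0.180$, so $P(z_0)<4Q(z_0)$. The first monotonicity covers $z\geq z_0$ and the second covers $z_0/R\leq z\leq z_0$, giving
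\[P(z)\leq4R^2Q(z)\quad\forall z\geq z_0/R.\]
By \eqref{r}, we may put $z=r/R$ here. Integrating and using $\|r\|_1\geq1$, we get
\[R^2\|1/r\|_2^2\leq1+4R^2(1-R^{-1})=(2R-1)^2\leq R^4,\]
which is \eqref{negative moment}.

Since $\rho_L$ is a multiple of $r$, Lemma \ref{centroid} together with \eqref{kappa} and \eqref{negative moment} yields
\[\frac{Nt}s\leq\big(N\|1/r\|_2\big)^{7/5}\leq N^{2.8}.\]
By Lemma \ref{lower} and $N\leq s$,
\[s^{2.82}\leq t\leq sN^{1.8}\leq s^{2.8},\]
and again $s=1$.

In both cases the normalized body $K$ is a ball, so the original body is an ellipsoid. This proves Theorem \ref{main}.

\section{Questions}
\begin{enumerate}
  \item Do the iterations of $K\mapsto\Lambda((IK)^{\ast})$ converge to the ball in the Banach--Mazur distance for every origin-symmetric convex body $K$?
  \item Let $n\geq3$. Is it true that $V(IK)V((IK)^{\ast})\geq V(K)V(K^{\ast})$, with equality only for ellipsoids? By \eqref{chain}, this would give another proof of Theorem \ref{main}. It would also answer the fifth problem of \cite{BP}, in which $IK$ is a dilate of $K^{\ast}$. Our argument does not cover that problem.
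\end{enumerate}

\end{document}
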